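\documentclass[11pt]{article}
\usepackage{amsmath, amsthm, amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem*{theorem*}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{conjecture}{Conjecture}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{rem}[theorem]{Remark}

\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Aff}{\mathbb{A}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cX}{\mathcal{X}}
\DeclareMathOperator{\Perm}{Perm}
\DeclareMathOperator{\Spec}{Spec}

\begin{document}

\title{Nonvanishing Graph Permanents and Orientations with Forbidden Out-Degrees}
\author{Claude}
\date{Autonomous unpublished manuscript}
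\maketitle

\begin{abstract}
Suppose each vertex $v$ of a graph carries a set $F(v)$ of forbidden out-degrees. Akbari, Dalirrooyfard, Ehsani, Ozeki and Sherkati conjectured that some orientation avoids all of these values, provided that the graph has an orientation in which each out-degree exceeds $|F(v)|$. We prove this conjecture. It follows that any $\lfloor \deg(v)/2\rfloor-1$ values can be avoided at each vertex. This is best possible for even degrees, and is one less than the conjectured bound for odd degrees.

Our tool is the graph permanent of Crump, DeVos and Yeats. We show that, for $p$ prime, a graph with at most $p$ vertices and $p$ edge-disjoint spanning trees has a spanning subgraph whose graph permanent is nonzero modulo $p$. More generally, we prove the permanent conjecture of Alon, Linial and Meshulam, with its sharp constant, for integer matrices with fewer than $p$ rows whose matroid is unchanged modulo $p$.
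\end{abstract}

\section{Introduction}

Let $G$ be a graph, and assign to each vertex $v$ a finite set $F(v)$ of integers. An orientation of $G$ is \emph{$F$-avoiding} if $\deg^+(v)\notin F(v)$ for every $v$. When the permitted out-degrees form intervals, the existence of such an orientation is a network flow problem. For arbitrary sets one asks instead how large the $F(v)$ may be. Akbari, Dalirrooyfard, Ehsani, Ozeki and Sherkati \cite{ADEOS} proposed two answers (see also \cite{BCMMW}).

\begin{conjecture}\label{conjor}
If $G$ has an orientation with $\deg^+(v)\ge |F(v)|+1$ for every $v$, then $G$ has an $F$-avoiding orientation.
\end{conjecture}

\begin{conjecture}\label{conjdeg}
If $|F(v)|\le \frac12(\deg(v)-1)$ for every $v$, then $G$ has an $F$-avoiding orientation.
\end{conjecture}

It is shown in \cite{ADEOS} that Conjecture~\ref{conjdeg} holds for bipartite graphs, and that $\deg(v)/4$ values can be avoided in general. Bradshaw, Chen, Ma, Mohar and Wu \cite{BCMMW} used the Combinatorial Nullstellensatz to reach $\lfloor \deg(v)/3\rfloor-1$, and $(\sqrt2-1-o(1))\deg(v)$ when the maximum degree is subexponential in the minimum degree. Ma and Lu \cite{MaLu} treated sets without two consecutive values, and Henderschedt and McDonald \cite{HM} treated regular graphs of degree at most six with a common forbidden set.

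We approach the problem through the \emph{graph permanent} of Crump, DeVos and Yeats \cite{CDY}, which originates in work of Alon, Linial and Meshulam \cite{ALM}. For a prime $p$ and a graph with $n+1$ vertices and $(p-1)n$ edges, this is the permanent modulo $p$ of $p-1$ stacked copies of the reduced incidence matrix, taken up to sign. The observation driving \cite{CDY} is that such a permanent is unchanged when one row is added to another in every copy. In other words, it does not depend on a choice of linear coordinates. We use the fact that it is also compatible with nonlinear changes of coordinates, being a value of the Cartier operator. A theorem of Deligne and Illusie then forces some permanent to be nonzero. The outcome is as follows.

\begin{theorem*}
Let $p$ be a prime.
\begin{itemize}
\item Let $A$ be an integer matrix with $n<p$ rows, none of whose nonzero $n\times n$ minors is divisible by $p$. If the columns of $A$ contain $p$ disjoint bases, then the stack of $p-1$ copies of $A$ has a square submatrix, using all rows, whose permanent is nonzero modulo $p$ (Theorem~\ref{main}).
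\item A graph with at most $p$ vertices and $p$ edge-disjoint spanning trees has a spanning subgraph with nonzero graph permanent modulo $p$ (Corollary~\ref{graphs}).
\end{itemize}
Now let $G$ be any graph.
\begin{itemize}
\item Conjecture~\ref{conjor} holds for $G$, even with weights on the edges (Theorem~\ref{avoid}).
\item If $|F(v)|\le\lfloor\deg(v)/2\rfloor-1$ for every $v$, then $G$ has an $F$-avoiding orientation. In particular, Conjecture~\ref{conjdeg} holds when all degrees are even (Corollary~\ref{degree}).
\end{itemize}
\end{theorem*}

\noindent We do not prove Conjecture~\ref{conjdeg} in full: at vertices of odd degree our bound is smaller by one.

The first statement is a case of a conjecture from \cite{ALM}, which predicts the same conclusion for any $p$ bases in characteristic $p$. That conjecture would give the optimal constant in the additive basis problem of Jaeger, Linial, Payan and Tarsi \cite{JLPT}. Yu \cite{Yu} obtained the conclusion from four bases when $p=3$, in every dimension. Our theorem restricts the dimension and the minors, but it uses exactly $p$ bases, and $p-1$ would not do. The application to orientations needs the exact constant and is unaffected by the restrictions, since there we are free to choose $p$.

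The proof also yields a statement about counting orientations, in which neither primes nor forbidden sets appear. Given a fixed orientation of a graph, call another orientation \emph{even} or \emph{odd} according to the parity of the number of edges that it reverses. The following is Theorem~\ref{parity}.

\begin{theorem*}
Let $f:V(G)\to\Z_{\ge0}$, and suppose $G$ has an orientation with $\deg^+(v)>f(v)$ for all $v$. Then, for some spanning subgraph of $G$, the numbers of even and of odd orientations with out-degree function $f$ are different.
\end{theorem*}

\section{Stacked matrices}

Our graphs are finite and may have parallel edges, but have no loops. The letter $p$ always denotes a prime. Let $A=(a_{i,e})$ be an integer matrix with $n\ge1$ rows and rank $n$, whose columns are indexed by a set $E$. A \emph{basis} is a set of $n$ columns that are independent over $\mathbb{Q}$. To each $e\in E$ and each $S\subseteq E$ we attach the polynomials
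\[ u_e=\sum_{i=1}^n a_{i,e}\,y_i, \qquad u_S=\prod_{e\in S}u_e. \]

\begin{definition}
For $S\subseteq E$ with $|S|=(p-1)n$, the \emph{stacked matrix} $M_S$ is the square matrix formed from the columns of $A$ in $S$ by repeating each row $p-1$ times. For $g\in\Fp[y_1,\dots,y_n]$, let $\lambda(g)$ be the coefficient of $(y_1\cdots y_n)^{p-1}$ in $g$.
\end{definition}

We write $dy=dy_1\wedge\cdots\wedge dy_n$.

\begin{lem}\label{coefficient}
If $|S|=(p-1)n$, then $\Perm(M_S)\equiv(-1)^n\lambda(u_S)\pmod p$. Moreover, $\lambda(g)=0$ whenever $g\,dy$ is the exterior derivative of a polynomial $(n-1)$-form over $\Fp$.
\end{lem}

\begin{proof}
A term of $u_S$ contributing to $\lambda$ assigns each column in $S$ to a row of $A$, using every row $p-1$ times. Each such assignment comes from $((p-1)!)^n$ terms of the permanent, and $(p-1)!\equiv-1\pmod p$. For the second claim, $g$ is a sum of partial derivatives, and $\lambda(\partial h/\partial y_i)$ is $p$ times a coefficient of $h$.
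\end{proof}

Thus the permanent depends only on the de Rham cohomology class of $u_S\,dy$. The row operations of \cite[Section 2]{CDY} are linear substitutions in this form.

\begin{definition}
The prime $p$ is \emph{good} for $A$ if $p>n$ and $p$ divides no nonzero $n\times n$ minor of $A$.
\end{definition}

\begin{rem}\label{goodrem}
Let $R=\Z_{(p)}$ be the ring of rationals with denominator prime to $p$, and suppose $p$ is good. Then every basis has determinant invertible in $R$. By Cramer's rule, when a column is expressed in a basis, each coefficient is zero or a unit of $R$. Repeating columns preserves goodness, as does deleting columns without lowering the rank.
\end{rem}

\section{Geometric Interpretation}

In this section $p$ is good for $A$, and $A$ has no zero column. We realise the span of the products $u_S$ as the space of sections of a line bundle. The underlying variety is the augmented wonderful variety of Braden, Huh, Matherne, Proudfoot and Wang \cite{BHMPW}. We give its charts in full, since we need them over $R$.

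Add a symbol $0$ to $E$ and put $u_0=1$. Each nonempty $S\subseteq E$ gives a map $\Aff^n_R\to\mathbb{P}^{|S|}_R$ with homogeneous coordinates $u_e$, $e\in S\cup\{0\}$.

\begin{definition}
Let $\cX$ be the closure of $\Aff^n_R$ in $\prod_{S}\mathbb{P}^{|S|}_R$ under these maps, with its reduced structure. Let $X$ be its fibre over $\Fp$, and let $\Delta=X\setminus\Aff^n_{\Fp}$.
\end{definition}

For a total order $\prec$ on $E\cup\{0\}$, put
\[ R_\prec=R\left[\,u_e/u_f \;:\; e\prec f,\ f\succeq0\,\right]\subseteq\mathbb{Q}(y_1,\dots,y_n). \]
Then $\Spec R_\prec$ is the open subset of $\cX$ on which, in every factor $S$, the coordinate of the largest element of $S\cup\{0\}$ is nonzero. These charts cover $\cX$. Indeed, given a point, choose as the largest element one whose coordinate is nonzero there in the factor $S=E$. Remove it from $S$ and repeat, until $0$ is chosen or is the only element left, and place any remaining elements below $0$. All generators of $R_\prec$ are then regular at the point.

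Fix an order. Let $b_1\prec\dots\prec b_n$ be the \emph{greedy basis}, consisting of the columns that are not in the span of smaller columns. Let $r$ be the number of $b_i$ below $0$, and put
\[ t_i=u_{b_i}\ \ (i\le r),\qquad t_{r+1}=\frac1{u_{b_{r+1}}},\qquad t_i=\frac{u_{b_{i-1}}}{u_{b_i}}\ \ (r+1<i\le n), \]
where $t_{r+1}$ is omitted if $r=n$. These $n$ elements of $R_\prec$ are algebraically independent.

\begin{lem}\label{charts}
We have $R_\prec=R[t_1,\dots,t_n][1/h]$ for a polynomial $h$ that is nonzero modulo $p$. In this chart, the complement of $\Aff^n_R$ is given by $t_{r+1}\cdots t_n=0$.
\end{lem}

\begin{proof}
For $e\in E$, let $i(e)$ be the largest index occurring when $u_e$ is written in terms of the $u_{b_i}$. Then $b_{i(e)}\preceq e$. Put $w_e=1$ if $e=0$ or $i(e)\le r$, and otherwise put
\[ w_e=u_{b_{i(e)}}=(t_{r+1}\cdots t_{i(e)})^{-1}. \]
The ratios $u_{b_j}/w_e$ with $j\le i(e)$ are distinct monomials in the $t_i$. By Remark~\ref{goodrem}, $g_e=u_e/w_e$ is therefore a polynomial in $R[t_1,\dots,t_n]$ that is nonzero modulo $p$. If $f\succeq0$, then $w_f=u_b$ for some $b\preceq f$, so $1/g_f=w_f/u_f$ lies in $R_\prec$.

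Consider a generator $u_e/u_f=(g_e/g_f)(w_e/w_f)$ of $R_\prec$. The factor $w_e/w_f$ is a monomial or the inverse of a nonconstant monomial. In the second case $w_e\ne1$, so $e\succ0$. Then $g_e$ is a unit of $R_\prec$, and hence $w_e/w_f\in R_\prec$. It follows that $R_\prec$ is obtained from $R[t_1,\dots,t_n]$ by inverting the $g_f$ with $f\succeq0$ and some of the $t_i$.

Finally, $\Aff^n_R$ is the locus where every $u_e$ is regular. The formula $u_e=w_eg_e$ shows that this holds where $t_{r+1}\cdots t_n\neq0$. Conversely, if $r<n$, then $u_{b_n}=(t_{r+1}\cdots t_n)^{-1}$ is regular only there.
\end{proof}

Consequently $X$ is a smooth projective variety of dimension $n$ containing $\Aff^n_{\Fp}$ as a dense open set. The boundary $\Delta$ is a divisor with simple normal crossings, and the pair $(X,\Delta)$ lifts to $R$, hence to $\Z/p^2\Z$. From now on we reduce all functions modulo $p$ and regard sheaves on $X$ as sheaves of rational functions or forms.

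On a chart, the sheaf $\Omega^1(\log\Delta)$ of logarithmic one-forms has the basis $dt_i$ $(i\le r)$, $dt_i/t_i$ $(i>r)$. An equivalent basis is
\begin{equation}\label{logbasis}
du_{b_i}\quad(i\le r),\qquad du_{b_i}/u_{b_i}\quad(i>r).
\end{equation}
So $\Omega^n(\log\Delta)$ is generated there by $dy/\nu$, where $\nu=u_{b_{r+1}}\cdots u_{b_n}$.

\begin{definition}
Let $\cN$ be the invertible sheaf of rational functions determined by $\cN\cdot\Omega^n(\log\Delta)=\cO_X\,dy$; on a chart it is generated by $\nu$. Let $\cL$ be the $\cO_X$-module generated by the products $u_S$, $S\subseteq E$. It is the pullback of $\cO(1,\dots,1)$ from the factors indexed by single columns.
\end{definition}

Let $\cC^j$ be the sheaf of $j$-forms whose coefficients, in the coordinates $y_1,\dots,y_n$, lie in $\cL$. It is a direct sum of copies of $\cL$.

\begin{lem}\label{complex}
The exterior derivative maps $\cC^j$ into $\cC^{j+1}$.
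\end{lem}

\begin{proof}
Let $\partial=\partial/\partial y_i$, so that each $\partial u_e$ is a constant. For $e\prec f$ and $f\succeq0$, the function
\[ \partial\!\left(\frac{u_e}{u_f}\right)=\frac1{u_f}\left(\partial u_e-\frac{u_e}{u_f}\,\partial u_f\right) \]
is regular on the chart. Hence $\partial$ preserves $\cO_X$. As $\partial u_S$ is a linear combination of the $u_{S\setminus\{e\}}$, it also preserves $\cL$.
\end{proof}

To compute the cohomology of $\cL$ we need the following theorem. A subvariety $Y$ of a product of projective spaces is \emph{multiplicity-free} if every product of $\dim Y$ hyperplane classes from the factors has degree $0$ or $1$ on $Y$.

\begin{theorem}[Brion \cite{Brion}]\label{brion}
Let $Y$ be an irreducible multiplicity-free closed subvariety of a product $P$ of projective spaces, over an algebraically closed field of any characteristic. If $L$ is a globally generated line bundle on $P$, then $H^0(P,L)\to H^0(Y,L)$ is surjective and $H^i(Y,L)=0$ for all $i>0$.
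\end{theorem}

Closures of linear spaces are well known to be multiplicity-free, and applying Brion's theorem to them is a standard device; see \cite{AB,EL}.

\begin{prop}\label{acyclic}
The space $H^0(X,\cL)$ is spanned by the products $u_S$, and $H^i(X,\cL)=0$ for $i>0$.
\end{prop}

\begin{proof}
We may extend scalars to the algebraic closure of $\Fp$. Take $n$ general hyperplanes, each pulled back from a prescribed factor. Their intersection misses $\Delta$, which has dimension $n-1$, and meets $X$ in a finite scheme. On $\Aff^n$ this scheme is defined by affine linear equations, so it is empty or a single reduced point. Thus $X$ is multiplicity-free. The sections of $\cO(1,\dots,1)$ restrict to the span of the $u_S$, and Theorem~\ref{brion} applies.
\end{proof}

\section{Nonvanishing of the Permanent}

We now bring in the hypothesis on disjoint bases, first for integer matrices and then for graphs.

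\subsection{Integer matrices}

The hypothesis is used only in the next lemma.

\begin{lem}\label{inclusion}
In the setting of the previous section, suppose $E$ contains $p$ disjoint bases. Then $\cN^p\cdot\Omega^j(\log\Delta)\subseteq\cC^j$ for every $j$.
\end{lem}

\begin{proof}
Work on a chart, and let $e_1\prec\dots\prec e_n$ be any basis. The columns up to $e_i$ have rank at least $i$, so $b_i\preceq e_i$. For $i>r$ we therefore have $e_i\succ0$, and $u_{b_i}/u_{e_i}$ is regular. Thus $\nu$ is a regular function times $u_{e_{r+1}}\cdots u_{e_n}$. Multiplying these expressions for $p$ disjoint bases shows that $\nu^p$ is a regular function times some $u_S$. Hence $\cN^p\subseteq\cL$.

Since $1/u_{b_i}$ is regular for $i>r$, the forms in \eqref{logbasis} have regular coefficients with respect to $dy_1,\dots,dy_n$. The same is true of their wedge products, and the lemma follows.
\end{proof}

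We use two results on differential forms in characteristic $p$. Here $\mathrm{Fr}$ denotes the Frobenius morphism and $\cH^j$ the $j$th cohomology sheaf of a complex. Part (1) is the logarithmic Cartier isomorphism. For part (2) see \cite[Section 4.2]{DI}; both parts are also proved in \cite[Sections 9 and 10]{EV}.

\begin{theorem}[Cartier; Deligne and Illusie]\label{di}
Let $Y$ be a smooth variety over $\Fp$ and let $\Delta$ be a divisor on $Y$ with simple normal crossings.
\begin{enumerate}
\item There are $\cO_Y$-linear isomorphisms
\[ C^{-1}:\Omega^j(\log\Delta)\longrightarrow\cH^j\big(\mathrm{Fr}_*\Omega^\bullet(\log\Delta)\big), \]
compatible with wedge products, that send a function $g$ to $g^p$ and $dg$ to the class of $g^{p-1}dg$.
\item If $\dim Y<p$ and $(Y,\Delta)$ lifts to a smooth scheme with a relative normal crossings divisor over $\Z/p^2\Z$, then $\mathrm{Fr}_*\Omega^\bullet(\log\Delta)$ is isomorphic, in the derived category of $\cO_Y$-modules, to the direct sum $\bigoplus_j\cH^j[-j]$ of its cohomology sheaves.
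\end{enumerate}
\end{theorem}

The idea of deducing surjectivity of a Cartier map from this theorem goes back to the work of Hara \cite{Hara} and of Mehta and Srinivas \cite{MS} on rational singularities.

\begin{theorem}\label{main}
Suppose $p$ is good for $A$ and the columns of $A$ contain $p$ disjoint bases. Then there is a set $S$ of $(p-1)n$ columns with $\Perm(M_S)\not\equiv0\pmod p$.
\end{theorem}

\begin{proof}
Delete any zero columns and form $(X,\Delta)$. Since $d$ commutes with multiplication by $p$th powers, the sheaves
\[ \cK^j=\cN^p\cdot\Omega^j(\log\Delta) \]
form a complex. By Lemmas~\ref{complex} and~\ref{inclusion} it is a subcomplex of $\cC^\bullet$. On $\Aff^n$, both complexes are the ordinary de Rham complex.

The projection formula gives $\mathrm{Fr}_*\cK^\bullet=\cN\otimes\mathrm{Fr}_*\Omega^\bullet(\log\Delta)$. By Theorem~\ref{di}(1),
\[ \cH^n(\mathrm{Fr}_*\cK^\bullet)\cong\cN\otimes\Omega^n(\log\Delta)=\cO_X\,dy. \]
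So $\cH^n(\cK^\bullet)$ has a global section whose restriction to $\Aff^n$ is the class of $(y_1\cdots y_n)^{p-1}dy$.

As $n<p$ and $(X,\Delta)$ lifts, Theorem~\ref{di}(2) applies. The decomposition survives tensoring with the line bundle $\cN$. Hence the natural map
\[ \mathbb{H}^n(X,\cK^\bullet)\longrightarrow H^0\big(X,\cH^n(\cK^\bullet)\big) \]
from hypercohomology is surjective. Choose a class $\alpha$ that maps to our section. Since $\Aff^n$ is affine, its top de Rham hypercohomology equals $H^0(\Aff^n,\cH^n)$, and both are the space of polynomial $n$-forms modulo exact forms. In that space, $\alpha$ restricts to the class of $(y_1\cdots y_n)^{p-1}dy$.

Now take the image of $\alpha$ in $\mathbb{H}^n(X,\cC^\bullet)$. By Proposition~\ref{acyclic} the terms of $\cC^\bullet$ have no higher cohomology, so
\[ \mathbb{H}^n(X,\cC^\bullet)=H^0(X,\cC^n)\big/\,dH^0(X,\cC^{n-1}). \]
The image is therefore represented by a form $g\,dy$, where $g$ is a linear combination of the products $u_S$. Restricting to $\Aff^n$, we see that
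\[ \big(g-(y_1\cdots y_n)^{p-1}\big)\,dy \]
is exact. Lemma~\ref{coefficient} gives $\lambda(g)=1$, so $\lambda(u_S)\ne0$ for some $S$. Homogeneity forces $|S|=(p-1)n$, and Lemma~\ref{coefficient} shows that $\Perm(M_S)\not\equiv0\pmod p$.
\end{proof}

\begin{rem}
For odd $p$ the number of bases cannot be lowered. Take $n=2$, with the forms $y_1$ and $y_2$ each occurring $p-2$ times, and $y_1+y_2$ and $y_1-y_2$ each occurring once. The prime $p$ is good and there are $p-1$ disjoint bases, but $\lambda\big((y_1y_2)^{p-2}(y_1^2-y_2^2)\big)=0$.
\end{rem}

\subsection{Graphs}

Let $H$ be a connected graph with $n+1$ vertices, and let $A$ be its signed incidence matrix with one row removed. The bases of $A$ are the spanning trees of $H$. Every minor of $A$ is $0$ or $\pm1$, so every prime $p>n$ is good. Up to sign, $\Perm(M_S)$ modulo $p$ is the graph permanent of the spanning subgraph with edge set $S$. Theorem~\ref{main} thus specialises as follows.

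\begin{corollary}\label{graphs}
If $H$ has $n+1\le p$ vertices and $p$ edge-disjoint spanning trees, then some spanning subgraph of $H$ with $(p-1)n$ edges has nonzero graph permanent modulo $p$.
\end{corollary}

\begin{rem}
Here too, $p-1$ trees do not suffice. Let $p\ge7$ with $p\equiv3\pmod4$, and replace each edge of $K_4$ by $(p-1)/2$ parallel edges. The result is a union of $p-1$ spanning trees. If its graph permanent were nonzero, it would have an orientation with $\deg^+(v)\equiv\deg^-(v)\pmod p$ at every vertex \cite[Section 5]{CDY}. The degrees are odd and less than $3p$, so two vertices would have net out-degree $p$ and two would have $-p$. But only $2p-2$ edges join the two pairs.
\end{rem}

\section{An application to forbidden out-degrees}

In \cite{ALM,CDY}, a nonzero stacked permanent certifies that a linear system has a solution with two permitted values for each variable. We need the same argument for lists of any size.

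\begin{theorem}[Alon \cite{Alon}]\label{nullstellensatz}
Let $q$ be a polynomial over a field in variables $x_e$, of degree $\sum_e\kappa_e$, in which $\prod_ex_e^{\kappa_e}$ has nonzero coefficient. If the $L_e$ are subsets of the field with $|L_e|>\kappa_e$, then $q$ is nonzero at some point of $\prod_eL_e$.
\end{theorem}

\begin{theorem}\label{lists}
Let $p$ be good for $A$, and let $L_e\subseteq\Fp$ be nonempty for each $e\in E$. Suppose the multiset with $|L_e|-1$ copies of each column $e$ contains $p$ disjoint bases. Then for every $c\in\Fp^n$ the system $Ax=c$ has a solution with $x_e\in L_e$ for all $e$.
\end{theorem}

\begin{proof}
Apply Theorem~\ref{main} to this multiset of columns. Let the resulting set $S$ contain $\kappa_e$ copies of column $e$, so that $\kappa_e\le|L_e|-1\le p-1$. The polynomial
\[ q=\prod_{i=1}^n\left(\Big(\sum_{e\in E}a_{i,e}x_e-c_i\Big)^{p-1}-1\right) \]
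has degree at most $(p-1)n=\sum_e\kappa_e$. Its coefficient at $\prod_ex_e^{\kappa_e}$ is $\Perm(M_S)/\prod_e\kappa_e!$, which is nonzero in $\Fp$. By Theorem~\ref{nullstellensatz}, $q(x)\ne0$ for some $x\in\prod_eL_e$, and then $Ax=c$ by Fermat's little theorem.
\end{proof}

For example, a graph as in Corollary~\ref{graphs} has an $\Fp$-flow for every assignment of two permitted values to each edge. When those values are $\pm1$, this is known without any bound on the number of vertices; see the recent work of Jafari \cite{Jafari} and Naserasr \cite{Naserasr}. For arbitrary pairs of values, Esperet, de Joannis de Verclos, Le and Thomass\'e \cite{EVLT} showed that edge-connectivity quadratic in $p$ suffices.

To treat forbidden out-degrees, we add a root vertex and let the edge from $v$ to the root record the out-degree of $v$. The next lemma provides the spanning trees.

\begin{lem}\label{trees}
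Let $W\subseteq V(G)$ be nonempty, let $f:W\to\Z_{\ge0}$, and let $D$ be an orientation of $G$ with $\deg^+_D(v)\ge f(v)+1$ for all $v\in W$. Suppose $p\ge2(f(v)+1)$ for all $v\in W$. Form a directed graph $H$ on $W$ and a new vertex $z$ as follows. For each $v\in W$,
\begin{enumerate}
\item keep exactly $f(v)+1$ arcs of $D$ leaving $v$, replacing any head outside $W$ by $z$;
\item add $p-f(v)-1$ new arcs from $v$ to $z$.
\end{enumerate}
Then the underlying graph of $H$ is the union of $p$ edge-disjoint spanning trees.
\end{lem}

\begin{proof}
In $H$, every vertex of $W$ has out-degree $p$ and $z$ has out-degree $0$. So there are $p|W|$ edges, none of them a loop. Let $Y$ be a set of at least two vertices. If $z\in Y$, then counting tails shows that $Y$ spans at most $p(|Y|-1)$ edges. If $z\notin Y$, then $Y$ spans only kept arcs, and their number is at most
\[ \sum_{v\in Y}(f(v)+1)\le\frac{p|Y|}2\le p(|Y|-1). \]
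By the theorem of Nash-Williams \cite{NW}, a graph in which every nonempty $Y$ spans at most $p(|Y|-1)$ edges is a union of $p$ forests. Since $H$ has $p|W|$ edges and $|W|+1$ vertices, these forests are disjoint spanning trees.
\end{proof}

Given weights on the edges, the \emph{out-weight} of a vertex in an orientation is the total weight of the edges leaving it. Conjecture~\ref{conjor} follows from the next theorem by taking all weights equal to one.

\begin{theorem}\label{avoid}
Let each edge $e$ of $G$ have a nonzero integer weight $\omega(e)$, and let each vertex $v$ have a finite set $F(v)\subseteq\Z$. Suppose $G$ has an orientation $D$ with $\deg^+_D(v)\ge|F(v)|+1$ whenever $F(v)\ne\emptyset$. Then $G$ has an orientation in which no vertex $v$ has its out-weight in $F(v)$.
\end{theorem}

\begin{proof}
Let $W=\{v:F(v)\ne\emptyset\}$, which we may assume is nonempty, and put $f(v)=|F(v)|$. Choose a prime $p$ larger than $|W|$, than every $2(f(v)+1)$, and than every $|\omega(e)|$. Construct $H$ as in Lemma~\ref{trees}.

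For $v\in W$ let $\mathbf{1}_v$ be the corresponding unit vector of $\Z^W$, and put $\mathbf{1}_v=0$ for $v\notin W$. Let $A$ have a column $\mathbf{1}_b-\mathbf{1}_a$ for each kept arc from $a$ to $b$, and a column $\mathbf{1}_v$ for each $v\in W$. This is a signed incidence matrix with the row of $z$ removed, so $p$ is good for $A$.

Write $s(v)$ for the out-weight of $v$ in $D$. Give the column of a kept arc $e$ the list $\{0,\omega(e)\}\subseteq\Fp$, and give the column $\mathbf{1}_v$ the list
\[ L_v=\Fp\setminus\{\,s(v)-j \bmod p\;:\;j\in F(v)\,\}. \]
Since $|L_v|-1\ge p-f(v)-1$, the multiset in Theorem~\ref{lists} contains, up to sign, a column for each edge of $H$. By Lemma~\ref{trees} it contains $p$ disjoint bases. Hence $Ax=0$ has a solution with every coordinate in its list.

In $D$, reverse the kept arcs $e$ for which $x_e=\omega(e)$. Reversing an arc $e$ from $a$ to $b$ lowers the out-weight of $a$ by $\omega(e)$ and raises that of $b$ by the same amount. By row $v$ of the equation $Ax=0$, the new out-weight of $v\in W$ is congruent to $s(v)-x_v$ modulo $p$. As $x_v\in L_v$, it is not congruent to any member of $F(v)$, and so it does not lie in $F(v)$.
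\end{proof}

\begin{corollary}\label{degree}
If $|F(v)|\le\lfloor\deg(v)/2\rfloor-1$ whenever $F(v)\neq\emptyset$, then $G$ has an $F$-avoiding orientation. In particular, Conjecture~\ref{conjdeg} holds for every graph whose degrees are all even.
\end{corollary}

\begin{proof}
Join the vertices of odd degree in pairs by new edges, orient each component along an Euler tour, and delete the new edges. Every vertex now has out-degree at least $\lfloor\deg(v)/2\rfloor$, so Theorem~\ref{avoid} applies. When $\deg(v)$ is even, an integer is at most $\frac12(\deg(v)-1)$ exactly when it is at most $\deg(v)/2-1$.
\end{proof}

Both statements are sharp, by an example from \cite{ADEOS}. In $K_{2k+1}$, with $k\ge1$, forbid the $k$ values $k,\dots,2k-1$ at every vertex. At most one vertex can have out-degree $2k$, so an $F$-avoiding orientation would have at most $2k+2k(k-1)=2k^2$ arcs. The graph has $2k^2+k$ edges.

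We can now prove the counting statement from the introduction.

\begin{theorem}\label{parity}
Let $f:V(G)\to\Z_{\ge0}$, and suppose $G$ has an orientation $D$ with $\deg^+_D(v)>f(v)$ for all $v$. Then, for some spanning subgraph of $G$, the numbers of even and of odd orientations with out-degree function $f$ are different.
\end{theorem}

\begin{proof}
For a set $T$ of arcs of $D$, put $Q_T=\prod_{(a,b)\in T}(y_a-y_b)$, with integer coefficients. Apply Lemma~\ref{trees} with $W=V(G)$ and a sufficiently large prime $p>|W|$. Corollary~\ref{graphs} and Lemma~\ref{coefficient} give a set $T$ and exponents $m_v\le p-f(v)-1$ with
\[ \lambda\Big(Q_T\prod_vy_v^{m_v}\Big)\ne0. \]
So $Q_T$ contains a monomial $\prod_vy_v^{\kappa_v}$ with $\kappa_v\ge f(v)$ for all $v$. Choose $T$ minimal with this property.

If $\kappa_v>f(v)$ for some $v$, then $\partial Q_T/\partial y_v$ also contains a monomial whose exponents are all at least $f$. This derivative is a signed sum of polynomials $Q_{T\setminus\{e\}}$, which contradicts minimality. Hence $\kappa=f$. On expanding $Q_T$, we see that the coefficient of $\prod_vy_v^{f(v)}$ is the number of even orientations of $(V(G),T)$ with out-degree function $f$, minus the number of odd ones.
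\end{proof}

What remains of Conjecture~\ref{conjdeg} is one further forbidden value at the vertices of odd degree. The orientation in the proof of Corollary~\ref{degree} gives out-degree $\frac12(\deg(v)+1)$ to one vertex of each pair, so Theorem~\ref{avoid} permits the conjectured number of values at half of these vertices. It cannot permit the conjectured number everywhere, because out-degrees sum to $|E(G)|$. A further idea is needed for that case.

\end{document}
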